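\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\Zh}{\widehat{\mathbb{Z}}_2}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ind}{ind}

\begin{document}

\title[Smooth Type of Lagrangian Submanifolds]{Smooth Type of Lagrangian
Submanifolds in Cotangent Bundles of Spheres and Lens Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction and main results} \label{S:intro}

This paper is about the diffeomorphism type of exact Lagrangian
submanifolds $L\subset T^*M$, where $M$ is a sphere or a lens space.
Both $L$ and $M$ are always \textit{closed and connected}, and
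$\pi:L\to M$ is the projection. Buhovsky~\cite{Bu} proved that a
Lagrangian $L\subset T^*S^{2k+1}$ with $H_1(L,\Z)=0$ has the mod $2$
cohomology of a sphere. Such an $L$ is exact, and we show that for odd
$k$ it is diffeomorphic to the standard sphere. For $n\equiv1\pmod4$
let $\Sigma_K$ denote the Kervaire $n$-sphere.

\begin{thm} \label{T:sphere}
Let $M$ be a homotopy sphere of dimension $n\geq5$ and let
$L\subset T^*M$ be an exact Lagrangian submanifold. If
$n\not\equiv1\pmod4$, then $\pi:L\to M$ is homotopic to a
diffeomorphism. If $n\equiv1\pmod4$, then $L$ is diffeomorphic to $M$
or to $M\#\Sigma_K$.
\end{thm}

Consequently, for $n\geq5$ and $n\not\equiv1\pmod4$, \textit{two
homotopy $n$-spheres have symplectomorphic cotangent bundles if and
only if they are diffeomorphic}. For example, the fifteen unoriented
homotopy $7$-spheres have pairwise non-symplectomorphic cotangent
bundles, all diffeomorphic to $S^7\times\R^7$.

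The second theorem of~\cite{Bu} computes the mod $2$ cohomology of
Lagrangians with fundamental group $\Z_m$ in the cotangent bundle of a
lens space $S^{2k+1}/\Z_m$. For odd $m$ we strengthen it as follows.

\begin{thm} \label{T:lens}
Let $M$ be the quotient of a homotopy sphere of odd dimension $n\geq5$
by a smooth free action of $\Z_m$, with $m$ odd, and let
$L\subset T^*M$ be an exact Lagrangian submanifold. Then $\pi$ is
homotopic to a homeomorphism. If $n\equiv3\pmod4$, it is homotopic to a
diffeomorphism. If $n\equiv1\pmod4$, then $L$ is diffeomorphic to $M$
or to $M\#\Sigma_K$.
\end{thm}

Here is what was known. After the homological results
of~\cite{Bu,Se,FSS,N}, Abouzaid and Kragh proved that $\pi$ is a
homotopy equivalence~\cite{A2,K}, and even a simple one~\cite{AK}, for
every $M$. With geometrization this determines $L$ when $M$ is a
$3$-dimensional sphere or lens space. For $n\geq5$ two obstructions
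remain: the normal invariant of $\pi$, and then a surgery obstruction.
For homotopy spheres of odd dimension, Abouzaid~\cite{A1} and Ekholm,
Kragh and Smith~\cite{EKS} showed that $L$ and $M$ agree, up to
orientation, modulo the group $bP_{n+1}$ of spheres which bound
parallelizable manifolds. Abouzaid, \'Alvarez-Gavela, Courte and
Kragh~\cite{AACK} showed that the normal invariant is always
$2$-torsion. For spheres it is a multiple of the Hopf class
$\eta$~\cite{AACK,AG,PS}, which settles some even dimensions such as
$n=8$, but not $n=10$. In the opposite direction, the recent
preprint~\cite{O} gives an exact Lagrangian in
$T^*(S^9\times S^{N-1})$, for some large $N$, which is diffeomorphic to
the base but not Hamiltonian isotopic to the zero-section.

We add two things to these results. First, for the manifolds above the
normal invariant vanishes. This settles all even dimensions $n\geq6$.
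Second, the signatures of the surgery obstruction vanish. To our
knowledge no constraint on that obstruction was known; the problem is
left open in the introductions of~\cite{AACK,AG}. For instance, no
exotic $7$-sphere had been excluded from $T^*S^7$, and for a lens space
as in Theorem~\ref{T:lens} with $m>1$ infinitely many homeomorphism
types of $L$ remained possible.

Our method does not compute the Arf invariant. Thus the last sentence
of Theorem~\ref{T:sphere} only recovers~\cite{A1,EKS}, and we do not
decide whether an exotic Kervaire sphere can occur. We do not treat
$n=4$ or lens spaces of even order.

The symplectic input is the existence theorem for generating functions
of Abouzaid, Courte, Guillermou and Kragh~\cite{ACGK}.
Section~\ref{S:gf} recalls it and computes the signatures.
Section~\ref{S:stable} contains the homotopy theory needed for the
normal invariant. The two theorems are deduced in
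Section~\ref{S:proofs}.

\section{Computations with generating functions} \label{S:gf}

\subsection{Tubes}
The material of this subsection is taken from~\cite{Wd,ACGK}. We follow
the formulation in~\cite[\S\S2--3]{AG}.

A \textit{tube} of index $k$ in $\R^N$ is the image, under a compactly
supported isotopy, of the half-space $\{x_N\leq0\}$ with a standard
trivial $k$-handle attached. A \textit{tube bundle} over a compact
manifold $B$ is a smooth family of tubes $T\subset B\times\R^N$. Call
$f:T\to(-\infty,0]$ \textit{admissible} if $f=x_N$ outside a compact
set and the boundary of each tube is the regular zero level of $f$ on
that tube. Admissible functions form a non-empty convex set. A single
tube carries one with exactly one critical point, non-degenerate of
index $k$.

If the fibrewise gradient $\nabla f$ is transverse to zero, its zero
set $W_f$ is a compact manifold, and $(b,v)\mapsto(b,\partial_bf(b,v))$
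is a Lagrangian immersion $W_f\to T^*B$. Recording also the value of
$f$ gives a Legendrian immersion $W_f\to T^*B\times\R$. We say that $f$
\textit{generates} $L$ if the first map is a diffeomorphism onto $L$.
We use the following facts about an exact Lagrangian $L\subset T^*M$.

\begin{enumerate}
\item[(G1)] The stable Gauss map $L\to U/O$ vanishes on all homotopy
groups~\cite{ACGK}.
\item[(G2)] If this map is null-homotopic, then $L$ is generated by an
admissible function on a tube bundle over $M$ (\cite{ACGK}; see
also~\cite[\S2.3]{AG}).
\item[(G3)] Tube bundles and their generating functions can be
stabilized, replacing $(k,N)$ by $(k,N+1)$ or $(k+1,N+1)$, without
changing $L$. The colimit $\mathcal T$ of the spaces of tubes has the
rational homology of $BO$ (\cite{Wd,Bo}; see~\cite[\S4]{ACGK}).
\end{enumerate}
\textit{We always take $k$ positive and even, and $N$ large.}

It is convenient to compactify. The map
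$(x',x_N)\mapsto e^{x_N}\mathrm{st}(x')$, where
$\mathrm{st}:\R^{N-1}\to S^{N-1}$ is inverse stereographic projection,
identifies $\R^N$ with the complement of a closed ray in $\R^N$. The
closure of the image of $T$ is a smooth bundle $E\subset B\times\R^N$
with fibre $S^k\times D^{N-k}$, and each fibre contains the origin in
its interior. The function $f$ extends to $E\setminus(B\times0)$ and
equals $\log|v|$ near $B\times0$. We use these coordinates from now on.

The map $\nabla f$ frames the normal bundle of
$W_f\subset B\times\R^N$. If $B$ is oriented, this orients $W_f$, and
$W_f\to B$ has degree $(-1)^k=1$. Write $\omega(B)=[B,QS^0]$ for the
unreduced stable cohomotopy ring, and let $u_f\in\omega(B)$ be the
Pontryagin--Thom class of $W_f$. The fibrewise Euler characteristic
$\chi(E)\in\omega(B)$ of Becker and Gottlieb is the class of the zero
set of any generic outward pointing vertical vector field. Modifying
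$\nabla f$ to be the field $v$ near the origin, we get
\begin{equation} \label{E:chi}
\chi(E)=1+u_f .
\end{equation}

\subsection{Signatures}
Let $B$ be a compact oriented $2d$-manifold and $\alpha$ a flat unitary
line bundle on it. We denote by $\sign_\alpha B$ the signature of the
possibly degenerate intersection form on $H_d(B;\alpha)$, the form
being multiplied by $i$ if $d$ is odd. Pull-backs of $\alpha$ are also
denoted by $\alpha$.

The next proposition is a version with boundary of the duality for
Legendrian submanifolds in~\cite{EES}. For the treatment of that
duality by difference functions see~\cite{BST}.

\begin{prop} \label{P:sign}
Let $f$ be an admissible function on a tube bundle over $B$,
independent of the collar coordinate near $\partial B$, with $\nabla f$
transverse to zero. Put $W=W_f$, and suppose that
\begin{enumerate}
\item[(i)] the Legendrian immersion $W\to T^*B\times\R$ is injective;
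\item[(ii)] the Lagrangian immersion $\partial W\to T^*(\partial B)$ is
injective.
\end{enumerate}
Then $\sign_\alpha W=\sign_\alpha B$ for every $\alpha$.
\end{prop}

\begin{proof}
\textit{Step 1: the difference function.} Remove the origin from each
fibre of $E$ and attach an infinite collar to its boundary, extending
$f$ by the collar coordinate. This gives a bundle $\widehat E\to B$
with a proper function $f:\widehat E\to\R$. Take $c$ large, so that all
fibrewise critical values lie in $(-c,0)$. On
$\widehat E\times_B\widehat E$ put
\[
\delta(b,v,w)=f(b,v)-f(b,w),\qquad \tau(b,v,w)=(b,w,v),
\]
\[
Y=\{\,|\delta|\leq c,\ |f(b,v)+f(b,w)|\leq4c\,\},\qquad
Y^t=Y\cap\{\delta\leq t\}.
\]
The values $\pm c$ of $\delta$ are fibrewise regular. On the
\textit{side} $|f(b,v)+f(b,w)|=4c$ of $Y$ neither $v$ nor $w$ is
critical, so the restriction of $\delta$ to the side has no fibrewise
critical points. Thus $Y\to B$ is a bundle of compact oriented
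manifolds with corners, and the side plays no role in the Morse theory
of $\delta$. We have $\dim Y=2\ell$, where $\ell=d+N$, and
$\delta\circ\tau=-\delta$.

The critical points of $\delta$ are the pairs of points of $W$ with the
same image in $T^*B$. By (i), those of value $0$ form the diagonal copy
of $W$. Near it write $v=x+y$ and $w=x-y$. Then
\begin{equation} \label{E:local}
\delta=h\cdot y,\qquad\text{where}\quad
h(b,x,y)=\int_{-1}^1\nabla f(b,x+ty)\,dt .
\end{equation}
Here $h$ is even in $y$ and equals $2\nabla f$ for $y=0$. If $p$ is a
retraction of a neighbourhood of $W$ onto $W$, then
$(p(b,x),h,y)\in W\times\R^N\times\R^N$ are therefore coordinates near
the diagonal copy of $W$, and in them $\tau$ only changes the sign of
$y$. In particular this critical manifold is Morse--Bott. Choose
$0<a<c$ such that $0$ is the only critical value in $[-a,a]$.

\textit{Step 2: pairings.} For $s<t$ in $\{-c,-a,a,c\}$ put
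$H_j(s,t)=H_j(Y^t,Y^s;\alpha)$. The intersection number of $\xi$ with
$\tau\xi'$ defines sesquilinear pairings
\[
\langle\xi,\xi'\rangle:\quad
H_j(s,t)\times H_{2\ell-j}(-t,-s)\longrightarrow\mathbb C .
\]
These are the usual pairings between the homology of the cobordism
$Y\cap\delta^{-1}[s,t]$ relative to its lower end and relative to its
upper end. Hence maps induced by inclusions are adjoint to each other,
and so are the connecting maps of triples, up to sign.

By (ii), the only critical value of $\delta$ on $Y|_{\partial B}$ is
$0$. So if $0\notin[s,t]$, the boundary of the cobordism between its
two ends is a product, and Lefschetz duality gives:
\begin{equation} \label{E:perfect}
\text{the pairing between $H_j(a,c)$ and $H_{2\ell-j}(-c,-a)$ is
perfect.}
\end{equation}

\textit{Step 3: two forms with the same signature.} The spaces
$A=H_\ell(-a,a)$ and $A'=H_\ell(-c,c)$ carry $(-1)^d$-hermitian forms.
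Let $D=H_\ell(-c,a)$, and let $U\subset A$ and $U'\subset A'$ be the
images of $D$. By adjointness both forms pull back to the same form on
$D$, the one given by the map $D\to H_\ell(-a,c)$. Hence $U$ and $U'$
have the same signature.

We claim that $U^\perp\subset U$. Let $\xi\in U^\perp$, and consider
the exact sequence
$D\to A\xrightarrow{\partial}H_{\ell-1}(-c,-a)$. For every
$\xi'\in H_{\ell+1}(a,c)$ the class $\partial\xi'\in A$ lies in $U$,
because it lifts to $D$ by the connecting map of the triple
$(Y^c,Y^a,Y^{-c})$. Therefore
$\langle\partial\xi,\xi'\rangle=\pm\langle\xi,\partial\xi'\rangle=0$.
By~\eqref{E:perfect} we get $\partial\xi=0$, so $\xi\in U$.

Similarly $U'^\perp\subset U'$. Indeed, let $\xi\in U'^\perp$ and
consider the exact sequence $D\to A'\to H_\ell(a,c)$. The map
$H_\ell(-c,-a)\to A'$ factors through $D$. So the image of $\xi$ in
$H_\ell(a,c)$ pairs trivially with $H_\ell(-c,-a)$, and vanishes
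by~\eqref{E:perfect}.

A subspace of a finite-dimensional hermitian space which contains its
own orthogonal has the signature of the whole space: after dividing by
the radical, the whole space is the sum of $U/U^\perp$ and a hyperbolic
space. Therefore $\sign A=\sign A'$.

\textit{Step 4: identification of the forms.} By~\eqref{E:local} and
Morse--Bott theory, $A\cong H_d(W;\alpha)$, a cycle in $W$
corresponding to its product with the descending disc $\{y=-h\}$. The
involution takes this disc to the transverse disc $\{y=h\}$. So the
form on $A$ is $\epsilon$ times the intersection form of $W$, for a
sign $\epsilon$ depending only on $d$ and $N$.

For $A'$, consider the inclusion of bundles of pairs
\[
(Y,Y^{-c})\subset
(\widehat E,\{f\leq-c\})\times_B(\widehat E,\{f\geq0\}).
\]
To study it on a fibre we may, since $c$ is large, deform $f$ there to
a function with one critical point. Then $\delta$ has one critical
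point, of index $N$, whose descending manifold is the product of the
descending and ascending manifolds of $f$. It follows that the
inclusion is a fibrewise homology isomorphism, and that the integral
homology of the fibre pair is $\Z$, in degree $N$. Moreover a generator
$e$ satisfies $e\cdot\tau e=\pm1$, with a sign depending only on $k$
and $N$. The homology local systems of the two factors on the right
have rank one and are Lefschetz dual, so their tensor product is
trivial. The Thom isomorphism now gives $A'\cong H_d(B;\alpha)$. It
carries the form on $A'$ to $\epsilon'$ times the intersection form of
$B$, for a sign $\epsilon'$ depending only on $d$, $k$ and $N$.

To compare the signs, take the constant family over $S^d\times S^d$
with one critical point in each fibre. Then $A=A'$, and $W=B$ as
oriented manifolds because $k$ is even. So $\epsilon=\epsilon'$, and
the proposition follows from Step 3.
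\end{proof}

For a map $g:M\to SO(N)$, let $M_g$ be the submanifold
$M\times0\subset M\times\R^N$ with the normal framing given by $g$.

\begin{prop} \label{P:cobordism}
Let $M$ be oriented, of odd dimension $n$, with $\pi_1(M)=\Z_m$ and
$m\geq1$. Suppose that $f$ generates $L\subset T^*M$. After
stabilizing $f$, the following holds. Let $g:M\to SO(N)$ be a map,
constant if $n\equiv3\pmod4$, and let
$V\subset M\times[0,1]\times\R^N$ be a framed cobordism from $M_g$ to
$W_f$. Then $\sign_\alpha V=0$ for every character $\alpha$ of $\Z_m$.
\end{prop}

\begin{proof}
The tube bundle and the universal covering define a map
$M\to\mathcal T\times B\Z_m$. By (G3) the target has no rational
homology in odd degrees, so its oriented bordism groups of odd degree
are torsion. Hence $r$ copies of this map, for some $r\geq1$, extend
over a compact oriented manifold $B$ with $\partial B=rM$. By
compactness, after stabilizing $f$ the tube bundle extends over $B$.
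So does every $\alpha$.

Extend $f$ to an admissible function over $B$, independent of the
collar coordinate near $\partial B$ and generic elsewhere. Then
$\nabla f$ is transverse to zero; call its zero set $W$. Condition (i)
of Proposition~\ref{P:sign} holds by multijet transversality, since a
double point of the Legendrian imposes $2N+\dim B+1$ conditions on the
$2N+\dim B$ variables $(b,v,w)$. Condition (ii) holds because $L$ is
embedded. Thus $\sign_\alpha W=\sign_\alpha B$.

Form the closed manifold $Z=W\cup_{rL}(-rV)\cup_{rM}(-B)$. By Novikov
additivity, $\sign_\alpha Z=-r\sign_\alpha V$. By the Atiyah--Singer
signature theorem, $\sign_\alpha Z$ does not depend on $\alpha$, and it
is zero if $n\equiv1\pmod4$. If $n\equiv3\pmod4$, then $g$ is constant
and the framings of the three pieces fit together. So $Z$ is a framed
submanifold of $B'\times\R^N$, where
$B'=B\cup r(M\times[0,1])\cup(-B)$ is the double of $B$. The projection
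$Z\to B'$ has degree one and pulls back the stable tangent bundle of
$B'$ to that of $Z$. Hirzebruch's theorem gives
$\sign Z=\sign B'=0$.
\end{proof}

\section{Computations in stable homotopy} \label{S:stable}

We write $\omega(S^n)=\Z\oplus\pi_n^s$. The aim of this section is the
following statement.

\begin{prop} \label{P:euler}
Let $E\to S^n$, $n\geq5$, be a smooth bundle of compact manifolds which
has a section and whose fibre is homotopy equivalent to $S^k$, with
$k>0$ even. Write $\chi(E)=2+z$ with $z\in\pi_n^s$. Then $z$ lies in
the image of the $J$-homomorphism, and $z=0$ unless
$n\equiv0,1\pmod8$.
\end{prop}

The restriction used in~\cite{AACK,AG} is that $z$ is a multiple of
$\eta$. It is due to B\"okstedt and Waldhausen~\cite{BW} and holds for
all spherical fibrations. We obtain a further equation for $z$ from the
smoothness of $E$, and then solve it.

We use the fibrewise fixed point index and its equivariant
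version~\cite{CJ,U}. It has the localization, homotopy and
commutativity properties, and equals the trace of the induced map of
fibrewise suspension spectra. The index of the identity is $\chi(E)$.
Over any base, a section splits the fibrewise spectrum
$\Sigma^\infty E_+$ as $\Sph\vee X$, where $\Sph$ is the sphere
spectrum and $X$ is a family of $k$-spheres. The Euler characteristic
of an invertible object $X$ is the scalar by which the flip acts on
$X\wedge X$. Hence (compare~\cite{AACK})
\begin{equation} \label{E:square}
(\chi(E)-1)^2=\chi(X)^2=1 .
\end{equation}
Over $S^n$ this says that $2z=0$.

\subsection{An equation for the Euler characteristic}
Let $C$ be the group of order two, $\Sph^C$ the fixed point spectrum of
the $C$-equivariant sphere, and $\omega_C(B)=[B,\Omega^\infty\Sph^C]$.
There are natural maps $\iota,\tr,P:\omega(B)\to\omega_C(B)$, given by
the trivial action, the transfer, and $P(a)=a\wedge a$. They satisfy
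$P(a+b)=P(a)+P(b)+\tr(ab)$. In the tom Dieck splitting
\[
\Sph^C\simeq\Sph\vee\Sigma^\infty BC_+
\]
the first summand is included by $\iota$. Let $\beta:\Sph^C\to\Sph$ be
the projection to the second summand followed by the collapse
$BC_+\to S^0$. Then $\beta\iota=0$ and $\beta\tr=\mathrm{id}$.

Regard $C$ as a subgroup of the circle $\mathbb T$. Then $\mathbb T/C$
acts on $\Sph^C$, by conjugation of $C$-maps between spheres of
$\mathbb T$-representations. The splitting is equivariant, with the
trivial action on $\Sph$ and the natural one on $BC=E\mathbb T/C$
(see~\cite[V.11]{LMS} and~\cite[\S5]{BHM}). Thus \textit{$\beta$ is
invariant under $\mathbb T/C$}.

Put $\theta=\beta P$. This operation, of the kind studied by
Segal~\cite{Sg}, is induced by a self-map of $QS^0$ and satisfies
\begin{equation} \label{E:add}
\theta(0)=\theta(1)=0,\qquad \theta(a+b)=\theta(a)+\theta(b)+ab .
\end{equation}
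It takes the class of a finite covering to the class of the covering by
two-element subsets of the fibres. It is additive on $\pi_n^s$ for
$n>0$.

\begin{lem} \label{L:equation}
In the situation of Proposition~\ref{P:euler}, $\theta(z)=-z$.
\end{lem}

\begin{proof}
Let $C$ act on the fibre product $E\times_{S^n}E$ by the flip $\tau$.
We compute the equivariant index $\ind(\tau)\in\omega_C(S^n)$ of the
$C$-map $\tau$ in two ways. (This invariant is modelled on the first
stage of the cyclotomic trace of~\cite{BHM}.)

Choose a fibrewise Riemannian metric which is a product near the
boundary. For nearby points $v,w$ of a fibre let $\kappa:[0,1]\to E$ be
the short geodesic from $v$ to $w$. The maps
$(v,w)\mapsto(\kappa(1-t),\kappa(t))$, for $0\leq t\leq\frac12$, are
defined near the diagonal and are equivariant. Each has the diagonal as
its fixed set. They deform $\tau$ to a retraction onto the diagonal, on
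which $C$ acts trivially. By the three properties of the index,
\[
\ind(\tau)=\iota\chi(E)=1+\iota(1+z).
\]

On the other hand, the suspension spectrum of the fibre product splits
as $\Sph\vee(C_+\wedge X)\vee(X\wedge X)$, and $\tau$ preserves the
summands. Its trace on the middle one is zero, since it acts without
fixed points on $C$. On the invertible object $X\wedge X$ it acts by a
scalar $\zeta\in\omega_C(S^n)$. The Euler characteristic of that object
is $P(\chi(X))$. Hence
\begin{equation} \label{E:zeta}
\iota(1+z)=\zeta\cdot P(1+z).
\end{equation}

We now show that $\beta(\zeta)=0$. The fibre of $X\wedge X$ is the
one-point compactification of $\R^k\oplus\mathbb C^{k/2}$, where $C$
acts by $-1$ on the second summand. Let $\rho_t$ be multiplication by
$e^{\pi it}$ on that summand. This is a path of $C$-maps from the
identity to $\tau=\rho_1$. In particular $\zeta=1+\zeta'$ with
$\zeta'\in\pi_n\Sph^C$. Let $\gamma(y)$, $y\in S^{n-1}$, be the
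clutching function of $X\wedge X$. It is a based family of
self-equivalences of the fibre which commute with $\rho_1$.

Consider the fibration over $S^{n-1}\times S^1\times S^1$ with the
commuting monodromies $\gamma(y)$ and $\rho_1$. Its stable classifying
map to $BGL_1(\Sph^C)$ has a top cell component in
$\pi_{n+1}BGL_1(\Sph^C)=\pi_n\Sph^C$, because a product of spheres
splits stably. The fibration is the mapping torus of $\tau$ acting on
the mapping torus of $\gamma$. The latter is the pull-back of
$X\wedge X$ by the collapse $q:S^{n-1}\times S^1\to S^n$. So the
component is $\pm\zeta'$. The fibration is also the mapping torus of
$\gamma$ acting on the mapping torus of $\rho_1$. When the latter is
trivialized by $\rho_t$, the map $\gamma$ becomes
\[
\gamma'(y,t)=\rho_t\,\gamma(y)\,\rho_t^{-1},\qquad
(y,t)\in S^{n-1}\times\R/\Z .
\]
Comparing the two descriptions, we obtain in
$\omega_C(S^{n-1}\times S^1)$
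\[
[\gamma']=[\gamma]\,(1\pm q^*\zeta')=[\gamma]\pm q^*\zeta' .
\]
Invariance of $\beta$ under $\mathbb T/C$ gives
$\beta[\gamma']=\beta[\gamma]$. Since $q^*$ is injective,
$\beta(\zeta')=0$.

Products of reduced classes on $S^n$ vanish, so~\eqref{E:zeta} reads
$\iota(1+z)=\zeta'+P(1+z)$. Applying $\beta$ and using~\eqref{E:add}
gives $0=\theta(1+z)=z+\theta(z)$.
\end{proof}

\subsection{Solutions of the equation}
Let $R$ be the $K(1)$-local sphere at the prime $2$, let $Q_0$ be the
$2$-localization of the zero component of $QS^0$, and let $\Zh$ be the
$2$-adic integers. The letter $\Gamma$ denotes an elementary abelian
$2$-group, and $A(\Gamma)$ its Burnside ring. We need the following
known results.

\begin{enumerate}
\item[(H1)] The norm $R_{hC}\to R^{hC}$ is a
$K(1)$-equivalence~\cite{HS}.
\item[(H2)] We have $\pi_0R=\Zh[\varepsilon]/(2\varepsilon,\varepsilon^2)$.
The additive integration map $R^0(B\Gamma)\to\pi_0R$ takes the class of
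the $\Gamma$-set $\Gamma/K$ to the $K(1)$-local cardinality
$|BK|=|BC|^{\rk K}$, and $|BC|=1+\varepsilon$
(Carmeli and Yuan~\cite[Theorem A]{CY}).
\item[(H3)] The group $[B\Gamma,Q_0]$ is the $2$-adic completion of the
augmentation ideal of $A(\Gamma)$, and its skeletal topology is the
$2$-adic one (the Segal conjecture for $\Gamma$, see~\cite{AGM}).
\item[(H4)] The mod $2$ cohomology of $Q_0$ is finite in each degree
and is detected by maps $B\Gamma\to Q_0$. This follows from the
Barratt--Priddy--Quillen theorem and Quillen's detection theorem for
symmetric groups (see~\cite[Ch.~3]{MM}).
\item[(H5)] The unit map $Q_0\to\Omega^\infty R$ factors as a loop map
$e:Q_0\to J$ which has a homotopy section, followed by a map which is
an isomorphism on $\pi_n$ for $n\geq2$. This is the splitting
$Q_0\simeq J\times\mathrm{Cok}\,J$ (see~\cite[Ch.~V, VIII]{May}).
\end{enumerate}

\begin{lem} \label{L:nil}
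Let $z\in\pi_nQ_0$, $n\geq2$, have zero image in $\pi_nR$. If
$\theta(z)=-z$, then $z=0$.
\end{lem}

\begin{proof}
Let $I(B)$ be the kernel of $\omega(B)\to R^0(B)$.

\textit{Step 1: $\theta$ preserves $I(B)$.} Geometric fixed points and
homotopy fixed points give a map $\Sph^C\to R\times R^{hC}$ with
$K(1)$-local target. On the summand $\Sph$, its first component is the
localization map. On the summand $\Sigma^\infty BC_+$, its first
component is zero and its second is a $K(1)$-equivalence, by (H1). So
this map is the $K(1)$-localization of $\Sph^C$, and the composite
$\Sph^C\xrightarrow{\beta}\Sph\to R$ factors through it. If $\bar a$ is
the image of $a\in\omega(B)$ in $R^0(B)$, the two components of $P(a)$
are $\bar a$ and the total square of $\bar a$ for the $E_\infty$-ring
$R$. Both vanish if $\bar a=0$, and then $\theta(a)\in I(B)$.

\textit{Step 2: $\theta^j(a)\to0$ for every $a\in I(B\Gamma)$.} Let
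$r=\rk\Gamma$. For $K\subset\Gamma$ let
$\varphi_K:A(\Gamma)\otimes\Zh\to\Zh$ count $K$-fixed points. These
homomorphisms are jointly injective. An invariant two-element subset of
a $\Gamma$-set is a pair of fixed points or an orbit of size two. There
are $2^r-1$ subgroups of index two, so
\begin{equation} \label{E:marks}
\begin{split}
\varphi_\Gamma(\theta a)
&=\binom{\varphi_\Gamma(a)}{2}
+\frac12\sum_{[\Gamma:K]=2}\bigl(\varphi_K(a)-\varphi_\Gamma(a)\bigr)\\
&=\frac12\varphi_\Gamma(a)^2-2^{r-1}\varphi_\Gamma(a)
+\frac12\sum_{[\Gamma:K]=2}\varphi_K(a).
\end{split}
\end{equation}
This formula extends to $A(\Gamma)$ by~\eqref{E:add}, and to
$[B\Gamma,Q_0]$ by (H3) and continuity.

An element of $I(B\Gamma)$ has augmentation zero, so by (H3) it can be
written as $\sum n_K[\Gamma/K]$ with $n_K\in\Zh$. By (H2),
\begin{equation} \label{E:constraints}
\sum_K n_K[\Gamma:K]=0,\qquad \sum_Kn_K=0,\qquad
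\sum_Kn_K\rk K\equiv0\pmod2 .
\end{equation}
Here we use that additive maps between finitely generated
$\Zh$-modules are $\Zh$-linear.

We argue by induction on $r$. For $r\leq1$ the first two equations give
$I(B\Gamma)=0$. Let $r\geq2$, and let $\Lambda$ be the set of
accumulation points of the sequence $\theta^j(a)$ in the compact group
$[B\Gamma,Q_0]$. Then $\theta(\Lambda)=\Lambda$. Let $a'\in\Lambda$. It
satisfies~\eqref{E:constraints} by Step 1. Since $\theta$ commutes with
restriction to subgroups, the inductive hypothesis gives
$\varphi_K(a')=0$ for all $K\neq\Gamma$. Put $t=\varphi_\Gamma(a')$.
M\"obius inversion of $\varphi_H=\sum_{K\supset H}n_K[\Gamma:K]$ gives
the coefficients of $a'$:
\[
n_K=(-1)^i\,2^{\,i(i-1)/2-i}\,t\qquad\text{if }[\Gamma:K]=2^i .
\]
So $t$ is even, $n_K=\pm t/2$ for $i=1,2$, and all other $n_K$ are
even. The number of subgroups of index $2$ is odd, and so is the number
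of subgroups of index $4$. The last condition in~\eqref{E:constraints}
therefore says that $\bigl((r-1)+(r-2)\bigr)t/2$ is even, that is,
$4\mid t$. By~\eqref{E:marks},
\[
\varphi_\Gamma(\theta a')=t\,(t/2-2^{r-1})\in2t\,\Zh .
\]
Since $\theta$ maps $\Lambda$ onto itself, $\varphi_\Gamma$ is
divisible on $\Lambda$ by every power of $2$. Hence $\Lambda=\{0\}$, as
required.

\textit{Step 3.} Let $s$ be a section of the map $e$ in (H5), and put
$p=\mathrm{id}-se:Q_0\to Q_0$. Then $ep$ is null-homotopic and
$p(z)=z$. By (H4), finitely many maps $a:B\Gamma\to Q_0$ detect the mod
$2$ cohomology of $Q_0$ in degrees at most $n+1$. For each of them
$pa\in I(B\Gamma)$. By Step 2, for large $j$ all the maps $\theta^jpa$
are null-homotopic on the $(n+2)$-skeleta. Then $\psi=\theta^jp$
induces zero on the reduced mod $2$ cohomology of $Q_0$ in degrees at
most $n+1$.

The mapping telescope of $\psi$ thus has no reduced mod $2$ homology in
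these degrees. Its homotopy groups are finite abelian $2$-groups, so by
the Hurewicz theorem it is $n$-connected. Hence $\psi$ is nilpotent on
$\pi_nQ_0$. But $\psi(z)=\pm z$, so $z=0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:euler}]
Since $2z=0$, we may regard $z$ as an element of $\pi_nQ_0$. We first
determine its image in $\pi_nR$. Recall the classical description of
this group for $n\geq5$. If $n\equiv3\pmod4$, the map
$\pi_nQ_0\to\pi_nR$ is the $2$-primary real $e$-invariant. If
$n\equiv0,1\pmod8$, the image of the $J$-homomorphism maps onto the
kernel of $\pi_nR\to\pi_nKO^\wedge_2$. For all other $n$ this kernel is
zero.

By the index theorem of Dwyer, Weiss and Williams~\cite{DWW}, for a
smooth bundle of compact manifolds with free fibre homology, the map
$QS^0\to\Omega^\infty K(\Z)$ takes $\chi(E)$ to the alternating sum of
the homology local systems. Over $S^n$ these are trivial. So $z$
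vanishes in $K_n(\Z)$, and hence in $\pi_nKO$.

If $n\equiv3\pmod4$, the $e$-invariant of $z$ vanishes too, because it
factors through $K_n(\Z)$, as observed by Quillen~\cite{Q}. Indeed, it
is induced by the unique lift of the unit $\Sph\to ko$ to the fibre of
the Pontryagin character $ko\to\Sigma^{n+1}H\Q$. The map $K(\Z)\to ko$
also lifts to this fibre, since $K_{n+1}(\Z)\otimes\Q=0$ by Borel's
theorem.

So for $n\not\equiv0,1\pmod8$ the image of $z$ in $\pi_nR$ is zero, and
$z=0$ by Lemmas~\ref{L:equation} and~\ref{L:nil}.

Let $n\equiv0,1\pmod8$. Then there is $z'$ in the image of $J$ such
that $z-z'$ vanishes in $\pi_nR$. For a vector bundle $\xi$ of even
rank over $S^n$, the gradient of the height function shows that
$\chi(S(\xi\oplus\R))=2+J(-1_\xi)$, where $-1_\xi\in\pi_nO$ is the
stable class of the automorphism $-1$ of $\xi$. The mapping torus of
this automorphism is the tensor product of $\xi$ with the M\"obius
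bundle. So $\xi\mapsto-1_\xi$ is multiplication by $\eta$ from
$\pi_nKO$ to $\pi_{n+1}KO=\pi_nO$, which is onto in these dimensions.
Thus $2+z'$ is the Euler characteristic of a linear sphere bundle, and
Lemma~\ref{L:equation} applies to $z'$ as well as to $z$.
Lemma~\ref{L:nil}, applied to $z-z'$, gives $z=z'$.
\end{proof}

\section{Proofs of theorems} \label{S:proofs}

\begin{proof}[Proof of Theorem~\ref{T:sphere}]
The plan is to build a normal cobordism from $M$ to $L$ using
Proposition~\ref{P:euler}, and to evaluate its surgery obstruction
using Proposition~\ref{P:cobordism}.

By~\cite{A2,K} the projection $\pi$ is a homotopy equivalence, so $L$
is a homotopy sphere. By (G1) and (G2) it is generated by an admissible
function $f$. If $n$ is odd, we stabilize $f$ as in
Proposition~\ref{P:cobordism}. Pull back the bundle $E$ by a homotopy
equivalence $S^n\to M$. By~\eqref{E:chi} and
Proposition~\ref{P:euler}, $u_f$ is the Pontryagin--Thom class of $M_g$
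for some $g:M\to SO(N)$, and $g$ can be taken constant if
$n\equiv3\pmod4$. Hence there is a framed cobordism
$V\subset M\times[0,1]\times\R^N$ from $M_g$ to $W_f\cong L$.

The projection $V\to M\times[0,1]$ is a normal map of degree one. It
restricts to the identity and to $\pi$ at the two ends. Let
$\sigma\in L_{n+1}(\Z)$ be its surgery obstruction relative to the
boundary. If $\sigma=0$, surgery turns $V$ into an $h$-cobordism over
$M$, and so $\pi$ is homotopic to a diffeomorphism.

If $n$ is even, then $L_{n+1}(\Z)=0$. If $n\equiv3\pmod4$, then
$\sigma=\frac18\sign V$, which is zero by
Proposition~\ref{P:cobordism}. If $n\equiv1\pmod4$, then
$L_{n+1}(\Z)$ has order two and is generated by the obstruction of the
Kervaire plumbing. If $\sigma\neq0$, we take the boundary connected sum
of $V$ with this plumbing at the end $M$. The obstruction becomes zero,
and $L$ is diffeomorphic to $M\#\Sigma_K$.
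\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:lens}]
By~\cite{AK}, $\pi$ is a simple homotopy equivalence. Since $m$ is odd,
the deck transformations preserve orientation. So the universal
coverings $\widetilde M\to M$ and $\widetilde L\to L$ induce
isomorphisms on homology with coefficients in $\Z[1/m]$. It follows
that \textit{in any cohomology theory, a class on $M$ or $L$ which
vanishes on the universal covering has odd order}.

The stable Gauss map is a class in $[L,U/O]=KO^1(L)$. By (G1) it
vanishes on the homotopy sphere $\widetilde L$, so it has odd order.
But $KO^1(L)[\frac12]$ is torsion-free. Indeed, only cohomology of odd
degree contributes to it in the Atiyah--Hirzebruch spectral sequence.
The only such group is $H^n(L;\Z[\frac12])=\Z[\frac12]$, and it
receives no differential because differentials have torsion image. So
the Gauss map is null-homotopic, and by (G2) $L$ is generated by an
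admissible function $f$. We stabilize it as in
Proposition~\ref{P:cobordism}.

Let $SG\subset QS^0$ be the component of $1$, with its multiplicative
infinite loop structure. By~\eqref{E:chi} and~\eqref{E:square}, the
class $u_f\in[M,SG]$ has order at most two. By
Proposition~\ref{P:euler}, its image in $[M,G/O]$ vanishes on
$\widetilde M$. This image thus also has odd order, and is trivial.
Hence $u_f$ comes from a map $g:M\to SO(N)$. If $n\equiv3\pmod4$, the
same argument applies to $u_f$ itself, and $g$ can be taken constant.

As in the previous proof we obtain a framed cobordism $V$ from $M_g$ to
$L$, now with a surgery obstruction $\sigma\in L^s_{n+1}(\Z[\Z_m])$.
The intersection forms of $M\times[0,1]$ are zero, so the
multisignature of $\sigma$ consists of the numbers $\sign_\alpha V$.
These vanish by Proposition~\ref{P:cobordism}. For odd $m$ the
multisignature is injective on $L^s_{n+1}(\Z[\Z_m])$ if
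$n\equiv3\pmod4$, and its kernel is the subgroup $L_{n+1}(\Z)$ of order
two if $n\equiv1\pmod4$ (see~\cite[\S\S13A, 14E]{Wall}).

If $\sigma=0$, surgery and the $s$-cobordism theorem show that $\pi$ is
homotopic to a diffeomorphism. Otherwise $n\equiv1\pmod4$, and we add
the Kervaire plumbing as before. Then $\pi$ is homotopic to a
diffeomorphism $L\to M\#\Sigma_K$ followed by the collapse
$M\#\Sigma_K\to M$. The collapse is homotopic to a homeomorphism, which
completes the proof.
\end{proof}

\begin{thebibliography}{AACK}

\bibitem[A1]{A1} M. Abouzaid, \emph{Framed bordism and Lagrangian
embeddings of exotic spheres}, Ann. of Math. 175 (2012).

\bibitem[A2]{A2} M. Abouzaid, \emph{Nearby Lagrangians with vanishing
Maslov class are homotopy equivalent}, Invent. Math. 189 (2012).

\bibitem[AACK]{AACK} M. Abouzaid, D. \'Alvarez-Gavela, S. Courte and
T. Kragh, \emph{Normal invariant of nearby Lagrangians via twisted
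derivative}, arXiv:2505.12515.

\bibitem[ACGK]{ACGK} M. Abouzaid, S. Courte, S. Guillermou and
T. Kragh, \emph{Twisted generating functions and the nearby Lagrangian
conjecture}, Duke Math. J. 174 (2025).

\bibitem[AK]{AK} M. Abouzaid and T. Kragh, \emph{Simple homotopy
equivalence of nearby Lagrangians}, Acta Math. 220 (2018).

\bibitem[AGM]{AGM} J. F. Adams, J. H. Gunawardena and H. Miller,
\emph{The Segal conjecture for elementary abelian $p$-groups}, Topology
24 (1985).

\bibitem[AG]{AG} D. \'Alvarez-Gavela, \emph{Framed bordism of
Lagrangian homotopy spheres via generating functions},
arXiv:2606.02409.

\bibitem[Bo]{Bo} M. B\"okstedt, \emph{The rational homotopy type of
$\Omega\mathrm{Wh}^{\mathrm{Diff}}(*)$}, in Lecture Notes in Math.
1051, Springer, 1984.

\bibitem[BHM]{BHM} M. B\"okstedt, W.-C. Hsiang and I. Madsen, \emph{The
cyclotomic trace and algebraic $K$-theory of spaces}, Invent. Math. 111
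(1993).

\bibitem[BW]{BW} M. B\"okstedt and F. Waldhausen, \emph{The map
$BSG\to A(*)\to QS^0$}, in Ann. of Math. Stud. 113, Princeton, 1987.

\bibitem[BST]{BST} F. Bourgeois, J. Sabloff and L. Traynor,
\emph{Lagrangian cobordisms via generating families: construction and
geography}, Algebr. Geom. Topol. 15 (2015).

\bibitem[Bu]{Bu} L. Buhovsky, \emph{Homology of Lagrangian submanifolds
in cotangent bundles}, arXiv:math/0312265.

\bibitem[CY]{CY} S. Carmeli and A. Yuan, \emph{Higher semiadditive
Grothendieck--Witt theory and the $K(1)$-local sphere}, Comm. Amer.
Math. Soc. 3 (2023), arXiv:2109.12233.

\bibitem[CJ]{CJ} M. Crabb and I. James, \emph{Fibrewise homotopy
theory}, Springer, 1998.

\bibitem[DWW]{DWW} W. Dwyer, M. Weiss and B. Williams, \emph{A
parametrized index theorem for the algebraic $K$-theory Euler class},
Acta Math. 190 (2003).

\bibitem[EES]{EES} T. Ekholm, J. Etnyre and J. Sabloff, \emph{A duality
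exact sequence for Legendrian contact homology}, Duke Math. J. 150
(2009).

\bibitem[EKS]{EKS} T. Ekholm, T. Kragh and I. Smith, \emph{Lagrangian
exotic spheres}, J. Topol. Anal. 8 (2016).

\bibitem[FSS]{FSS} K. Fukaya, P. Seidel and I. Smith, \emph{Exact
Lagrangian submanifolds in simply-connected cotangent bundles}, Invent.
Math. 172 (2008).

\bibitem[HS]{HS} M. Hovey and H. Sadofsky, \emph{Tate cohomology lowers
chromatic Bousfield classes}, Proc. Amer. Math. Soc. 124 (1996).

\bibitem[K]{K} T. Kragh, \emph{Parametrized ring-spectra and the nearby
Lagrangian conjecture}, with an appendix by M. Abouzaid, Geom. Topol.
17 (2013).

\bibitem[LMS]{LMS} L. G. Lewis, J. P. May and M. Steinberger,
\emph{Equivariant stable homotopy theory}, Lecture Notes in Math. 1213,
Springer, 1986.

\bibitem[MM]{MM} I. Madsen and R. J. Milgram, \emph{The classifying
spaces for surgery and cobordism of manifolds}, Ann. of Math. Stud. 92,
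Princeton, 1979.

\bibitem[M]{May} J. P. May, \emph{$E_\infty$ ring spaces and $E_\infty$
ring spectra}, Lecture Notes in Math. 577, Springer, 1977.

\bibitem[N]{N} D. Nadler, \emph{Microlocal branes are constructible
sheaves}, Selecta Math. 15 (2009).

\bibitem[O]{O} OpenAI, \emph{A counterexample to the nearby Lagrangian
conjecture}, preprint, 2026, github.com/openai/math.

\bibitem[PS]{PS} N. Porcelli and I. Smith, \emph{Bordism of flow
modules and exact Lagrangians}, preprint, 2024.

\bibitem[Q]{Q} D. Quillen, \emph{Letter to Milnor on
$\mathrm{Im}(\pi_iO\to\pi_i^s\to K_i\Z)$}, in Lecture Notes in Math.
551, Springer, 1976.

\bibitem[Sg]{Sg} G. Segal, \emph{Operations in stable homotopy theory},
in New developments in topology, Cambridge, 1974.

\bibitem[Se]{Se} P. Seidel, \emph{Exact Lagrangian submanifolds in
$T^*S^n$ and the graded Kronecker quiver}, in Different faces of
geometry, Kluwer, 2004.

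\bibitem[U]{U} H. Ulrich, \emph{Fixed point theory of parametrized
equivariant maps}, Lecture Notes in Math. 1343, Springer, 1988.

\bibitem[Wd]{Wd} F. Waldhausen, \emph{Algebraic $K$-theory of spaces, a
manifold approach}, in CMS Conf. Proc. 2, Amer. Math. Soc., 1982.

\bibitem[Wa]{Wall} C. T. C. Wall, \emph{Surgery on compact manifolds},
second edition, Amer. Math. Soc., 1999.

\end{thebibliography}

\end{document}
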